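\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\ends}{ends}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Isolating a Vertex of the Wrong Sign:\\ Recognizing Pfaffian Graphs in Randomized NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is Pfaffian if its edges can be oriented so that all perfect matchings have the same sign.
These are the graphs whose perfect matchings can be counted by Kasteleyn's method.
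Robertson, Seymour, and Thomas, and independently McCuaig, showed how to recognize bipartite Pfaffian graphs in polynomial time.
For general graphs the recognition problem has remained open.
We solve it in randomized polynomial time with one-sided error, and in fact in $\mathrm{coRNC}^2$.
The algorithm also outputs the affine space of all Pfaffian orientations.

The proof is short and uses no structure theory.
The sign of a perfect matching is a quadratic function of its indicator vector over $\F_2$.
We show that the Isolation Lemma lets one compute all equations of bounded degree that hold on the vertices of a perfect matching polytope, or of any linear matroid parity polytope.
We do not remove the randomness, but we confine it: the recognition problem reduces, in deterministic polynomial time, to identity testing for symbolic determinants in which each variable occurs a bounded number of times.
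\end{abstract}

\tableofcontents

\section{Introduction}

Mulmuley, Vazirani, and Vazirani~\cite{MVV87} showed that small random weights on a ground set single out, with good probability, one lightest member of any family of subsets.
This Isolation Lemma gives an algorithm whenever the family has a generating polynomial that can be evaluated efficiently.
Perfect matchings are the standard example.
Less obvious ones are shortest pairs of disjoint paths~\cite{BH14} and their generalization to $(A+B)$-path packings~\cite{HN18}.

Much work has gone into replacing the random weights by explicit ones.
Quasi-polynomial constructions are known for bipartite matchings~\cite{FGT16}, matroid intersection~\cite{GT17}, and general matchings~\cite{ST17}.
Gurjar, Thierauf, and Vishnoi~\cite{GTV17} treated the question as one about the vertices of a $0/1$ polytope.
They obtained quasi-polynomial weights whenever the \emph{linear} equations of every face can be written with a totally unimodular matrix.
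More recently, bipartite matching was placed in NC by other means~\cite{CGGRT26}, and Hoza derandomized isolation for paths, proving $\mathrm{NL}=\mathrm{UL}$ (see~\cite{PV26}).

We keep the polytope viewpoint of~\cite{GTV17}, but look at the equations of \emph{higher degree} that the vertices satisfy.
For the perfect matching polytope, the linear equations are well understood over every field, by Lov\'asz's theory of the matching lattice~\cite{Lov87}.
The quadratic equations over $\F_2$ already contain one of the oldest open problems of matching theory.

\paragraph{Pfaffian graphs.}
Kasteleyn~\cite{Kas67} counted the perfect matchings of a planar graph by orienting its edges so that no two terms cancel in the Pfaffian of the skew adjacency matrix.
A graph that admits such an orientation is called \emph{Pfaffian}.
Can one decide efficiently whether a given graph is Pfaffian?

For bipartite graphs this is P\'olya's permanent problem.
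It is equivalent to deciding whether a digraph has an even cycle~\cite{VY89}.
Little~\cite{Lit75} characterized the bipartite Pfaffian graphs.
A polynomial-time algorithm came much later, from the structure theorem of Robertson, Seymour, and Thomas~\cite{RST99} and McCuaig~\cite{McC04}.
Near-bipartite graphs have also been settled~\cite{FL01,ML10}.
For general graphs the problem is in coNP~\cite{VY89}.
Norine and Thomas~\cite{NT08} found an infinite family of minimally non-Pfaffian graphs, which rules out a direct analogue of Little's theorem.
To our knowledge, no polynomial-time algorithm, deterministic or randomized, has been given.
We refer to~\cite{Tho06,LM24} for accounts of the problem.

We show that Pfaffian graphs can be recognized in randomized polynomial time, and even in $\mathrm{coRNC}^2$; see Theorem~\ref{thm:main}.
The argument has two steps.
First, an orientation is Pfaffian exactly when a certain quadratic polynomial over $\F_2$ is constant on the perfect matchings, and this polynomial depends affinely on the orientation.
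Second, for any polynomial $q$ of bounded degree, the matchings on which $q$ is nonzero have a generating polynomial that is easy to evaluate.
So if some matching has the wrong sign, we can isolate one and detect it.
The second step works for linear matroid parity over any fixed prime field; see Theorem~\ref{thm:equations}.

\paragraph{Relation to earlier work.}
The ingredients of this proof are known, and the contribution lies in combining them.
The expression of the sign by crossings is classical (see~\cite{Ste90}), and Norine~\cite{Nor08} used crossings to characterize Pfaffian graphs.
The generating polynomial of parity bases is due to Lov\'asz~\cite{Lov79}.
The closest algorithmic work is that of Bj\"orklund, Husfeldt, and Kaski~\cite{BHK22}.
They find a shortest even directed cycle in randomized polynomial time by comparing a permanent with a determinant modulo~$4$.
That technique goes back to Valiant~\cite{Val79}.
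It was applied to disjoint paths in~\cite{BH14}, and with hafnians in place of permanents in~\cite{HN18}.
For a fixed orientation, our test amounts to comparing a hafnian with a Pfaffian modulo~$4$.
We carry out this comparison with second derivatives of one Pfaffian modulo~$2$, which handles all orientations at once and runs in parallel.

\paragraph{What remains open.}
We do not obtain a deterministic algorithm, nor a proof that the problem is in NP.
The families we isolate are not known to satisfy the hypothesis of~\cite{GTV17}.
As a step in this direction, we show that a bounded number of derivatives at one suitable point reveals all equations of bounded degree; see Theorem~\ref{thm:local}.
This reduces the problem to identity testing for read-$k$ determinants, for an absolute constant~$k$; see Theorem~\ref{thm:reduction}.

\section{Our Results}

\subsection{Recognizing Pfaffian graphs}

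Let $G=(V,E)$ be a simple graph with $V=\{1,\dots,n\}$ and $m\ge1$ edges.
We assume that $n$ is even, since otherwise there is no perfect matching.
We encode an orientation by a vector $\sigma\in\F_2^E$: an edge $ij$ with $i<j$ points from $i$ to $j$ if $\sigma_{ij}=0$, and from $j$ to $i$ otherwise.
Let $A_\sigma$ be the skew-symmetric matrix whose entry $(i,j)$, for $i<j$, is $(-1)^{\sigma_{ij}}$ if $ij\in E$ and $0$ otherwise.
Each perfect matching $M$ contributes a term $\pm1$ to $\Pf A_\sigma$, called the \emph{sign} of~$M$.

\begin{definition}[Pfaffian graph]
An orientation is \emph{Pfaffian} if all perfect matchings have the same sign.
A graph is \emph{Pfaffian} if it has a Pfaffian orientation.
\end{definition}

\begin{theorem}[\textbf{Main Result}]\label{thm:main}
There is a randomized algorithm that runs in time $O(\log^2 n)$ on $n^{O(1)}$ processors and, given any graph $G$, outputs a possibly empty affine subspace $\mathcal O\subseteq\F_2^E$ such that
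\begin{enumerate}
\item $\mathcal O$ always contains every Pfaffian orientation of $G$, and
\item with probability at least $1-2^{-n}$, every orientation in $\mathcal O$ is Pfaffian.
\end{enumerate}
In particular, deciding whether a graph is Pfaffian, and deciding whether a given orientation is Pfaffian, are both in $\mathrm{coRNC}^2\subseteq\mathrm{coRP}$.
\end{theorem}

\noindent
Thus the recognition problem is not coNP-complete unless $\mathrm{NP}=\mathrm{RP}$.

\begin{remark}
The disjoint union of $G$ and $K_{3,3}$ is Pfaffian if and only if $G$ has no perfect matching.
Hence a deterministic version of Theorem~\ref{thm:main} would put perfect matching for general graphs in NC.
\end{remark}

When an orientation is not Pfaffian, we can find a shortest witness.
A cycle of even length is \emph{evenly oriented} if an even number of its edges point in each direction around it.

\begin{corollary}[Shortest evenly oriented cycle]\label{cor:cycle}
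Given an oriented graph, a perfect matching $M_0$, and polynomially bounded positive integer edge lengths, one can find in $\mathrm{RNC}^2$ a shortest evenly oriented $M_0$-alternating cycle, if there is one.
\end{corollary}

\noindent
For bipartite graphs this is a form of the shortest even cycle problem solved in~\cite{BHK22}.

\subsection{Low-degree equations of a polytope}

Fix a prime $p$.
An instance of \emph{linear matroid parity} over $\F_p$ consists of a set $E$ of size $m$ and two vectors $b_e,c_e\in\F_p^n$ for each $e\in E$, where $n$ is even.
A set $B\subseteq E$ of size $n/2$ is a \emph{parity base} if the $n$ vectors $b_e,c_e$ with $e\in B$ are linearly independent.
Let $\B$ be the family of parity bases.
If $E$ is the edge set of a graph, and $b_e,c_e$ are the unit vectors of the endpoints of $e$, then $\B$ is the family of perfect matchings.
The common bases of two matroids represented over $\F_p$ are another special case.

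For $U\subseteq E$ we write $z^U=\prod_{e\in U}z_e$.
Let $\mathcal P_d$ be the space of multilinear polynomials $q=\sum_{|U|\le d}q_Uz^U$ over $\F_p$.
We write $q(B)=\sum_{U\subseteq B}q_U$ for the value of $q$ at the indicator vector of $B$.
The \emph{equations of degree $d$} of $\B$ form the space
\[
Q_d(\B):=\{\,q\in\mathcal P_d\mid q(B)=0\text{ for all }B\in\B\,\}.
\]

\begin{theorem}[\textbf{Equations via Isolation}]\label{thm:equations}
Fix $p$ and $d$.
Given a linear matroid parity instance over $\F_p$, the following can be done in $\mathrm{RNC}^2$, with failure probability at most $2^{-n}$.
\begin{enumerate}
\item Compute a linear system whose solution space is $Q_d(\B)$.
Even on failure, the solution space contains $Q_d(\B)$.
\item Given $q\in\mathcal P_d$ and polynomially bounded nonnegative integer costs on $E$, find a cheapest $B\in\B$ with $q(B)\ne0$, if there is one.
\end{enumerate}
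\end{theorem}

\subsection{A local test for equations}\label{sec:localresults}

Now let $p=2$, and let $\B\neq\emptyset$ be the family of perfect matchings of $G$.
Take a variable $x_e$ for each edge.
For $q\in\mathcal P_d$ and $U\subseteq E$, define
\[
f_q:=\sum_{M\in\B}q(M)\,x^M,
\qquad
g_U:=\sum_{M\in\B,\ M\supseteq U}x^M .
\]
Then $f_q=\sum_Uq_Ug_U$, and $q\in Q_d(\B)$ if and only if $f_q=0$.
Write $\partial_J=\prod_{e\in J}\partial/\partial x_e$.
Fix an integer $s=s(d)$ with
\begin{equation}\label{eq:s}
(s+1)^d(2s+1)^{2d}<2^s .
\end{equation}
For $d=2$ one can take $s=36$.

For $S\subseteq E$ with $|S|=s$, let $N_S(x)$ be the matrix with entries $\partial_Jg_U$.
Its rows are indexed by the sets $U\subseteq E$ with $|U|\le d$, and its columns by the sets $J\subseteq S$.
Let $N'_S(x)$ be the same matrix without the column $J=S$.

\begin{definition}[Good point]
Let $K$ be a field of characteristic $2$.
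A point $a\in K^E$ is \emph{good} if, for every $S\subseteq E$ of size $s$, the rank of $N'_S(a)$ equals the rank of $N'_S(x)$ over $K(x)$.
\end{definition}

\begin{theorem}[\textbf{Local Test}]\label{thm:local}
Let $a$ be a good point and $q\in\mathcal P_d$.
Then $q\in Q_d(\B)$ if and only if $\partial_Jf_q(a)=0$ for all $J\subseteq E$ with $|J|<s$.
\end{theorem}

The matrices $N'_S$ have a bounded number of columns, however large the graph is.
This is what makes the theorem useful.
A \emph{read-$k$ determinant} is the determinant of a matrix whose entries are constants or variables, with each variable occurring at most $k$ times.

\begin{theorem}[Reduction to bounded-read determinants]\label{thm:reduction}
For every $d$ there is a $k$ such that $Q_d(\B)$ can be computed from $G$ in deterministic polynomial time, given an oracle that tests whether a read-$k$ determinant over a finite field of characteristic $2$ is the zero polynomial.
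In particular, there is an absolute constant $k$ for which such an oracle suffices to compute the affine space of Pfaffian orientations of any graph.
\end{theorem}

\section{Equations via Isolation: Proof of Theorem~\ref{thm:equations}}

We use the Isolation Lemma in the following form.

\begin{lemma}[Isolation Lemma~\cite{MVV87}]\label{lem:isolation}
Let $\mathcal A\subseteq2^E$ be nonempty, $|E|=m$, and $W\ge2m$.
Choose $w\colon E\to\{1,\dots,W\}$ uniformly at random.
With probability at least $1/2$, exactly one member of $\mathcal A$ has minimum weight.
\end{lemma}

\noindent
We let $W$ be the least power of two that is at least $2m$.
We also need two standard facts.

\begin{fact}[\cite{Lov79}]\label{fac:lovasz}
For a linear matroid parity instance,
\[
f(x):=\Pf\Big(\sum_{e\in E}x_e\,(b_ec_e^{T}-c_eb_e^{T})\Big)=\sum_{B\in\B}\delta_B\,x^B ,
\]
where $\delta_B\neq0$ is the determinant of the matrix with the column pairs $(b_e,c_e)$, $e\in B$.
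\end{fact}

\begin{fact}\label{fac:nc}
For fixed $p$, the following are in $\mathrm{NC}^2$:
computing the Pfaffian of an alternating matrix over $\F_p[t]$ with entries of polynomially bounded degree~\cite{MSV04,BCP83},
and computing the solution space of a linear system over $\F_p$~\cite{BGH82,Mul87}.
\end{fact}

For $q\in\mathcal P_d$ define
\[
f_q(x):=\sum_{B\in\B}q(B)\,\delta_B\,x^B .
\]
For $p=2$ we have $\delta_B=1$, so this agrees with Section~\ref{sec:localresults}.
The monomials of $f_q$ correspond to the members of
\[
\B_q:=\{\,B\in\B\mid q(B)\ne0\,\}.
\]
For a weight function $w$, let $t^w$ denote the point $(t^{w(e)})_{e\in E}$.

\begin{claim}\label{cla:evaluate}
For fixed $d$ and polynomially bounded $w\ge0$, the matrix of the linear map
$q\mapsto f_q(t^w)$ from $\mathcal P_d$ to $\F_p[t]$ can be computed in $\mathrm{NC}^2$.
\end{claim}

\begin{proof}
The operator $x^U\partial_U$ fixes the monomial $x^B$ if $U\subseteq B$, and sends it to zero otherwise.
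Therefore
\begin{equation}\label{eq:fq}
f_q=\sum_{|U|\le d}q_U\,x^U\partial_Uf .
\end{equation}
Since $f$ is multilinear, $\partial_ef=f|_{x_e=1}-f|_{x_e=0}$.
Hence $\partial_Uf(t^w)$ is a signed sum of $2^{|U|}$ values of $f$.
Each value is a Pfaffian over $\F_p[t]$ by Fact~\ref{fac:lovasz}.
There are $O(m^d)$ of these Pfaffians, and we compute them in parallel by Fact~\ref{fac:nc}.
\end{proof}

\begin{claim}\label{cla:detect}
If $q\in Q_d(\B)$, then $f_q(t^w)=0$ for every $w$.
If $q\notin Q_d(\B)$ and $w$ is chosen as in Lemma~\ref{lem:isolation}, then $f_q(t^w)\ne0$ with probability at least $1/2$.
\end{claim}

\begin{proof}
In the first case $f_q=0$.
In the second case $\B_q$ is nonempty.
With probability at least $1/2$ it has a unique lightest member $B$.
Then the coefficient of $t^{w(B)}$ in $f_q(t^w)$ is $q(B)\delta_B\ne0$.
\end{proof}

\paragraph{Part 1.}
Let $D=\dim\mathcal P_d=O(m^d)$ and $N=\lceil D\log_2p\rceil+n$.
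Choose $w_1,\dots,w_N$ independently as in Lemma~\ref{lem:isolation}.
Output the system
\[
f_q(t^{w_i})=0\qquad(i=1,\dots,N)
\]
in the unknown coefficients of $q$.
By Claim~\ref{cla:evaluate}, it is a linear system of polynomial size and is computed in $\mathrm{NC}^2$.
By Claim~\ref{cla:detect}, every $q\in Q_d(\B)$ is a solution, and any other $q$ is a solution with probability at most $2^{-N}$.
There are $p^D$ polynomials $q$.
So the solution space equals $Q_d(\B)$ except with probability at most $p^D2^{-N}\le2^{-n}$.

\paragraph{Part 2.}
Let $\kappa$ be the cost function, and suppose that $\B_q\ne\emptyset$.
Choose $w$ as in Lemma~\ref{lem:isolation}, and put $w'=(mW+1)\kappa+w$.
The members of $\B_q$ that minimize $w'$ are those that minimize $w$ among the cheapest members.
Apply Lemma~\ref{lem:isolation} to the family of cheapest members.
With probability at least $1/2$, the minimizer $B^*$ of $w'$ in $\B_q$ is unique.

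In that event, $w'(B^*)$ is the lowest exponent in $f_q(t^{w'})$.
For $e\in E$, let $q_e\in\mathcal P_{d+1}$ be $z_eq$ reduced modulo $z_e^2-z_e$.
Then $\B_{q_e}=\{B\in\B_q\mid e\in B\}$.
Hence $e\in B^*$ if and only if $t^{w'(B^*)}$ occurs in $f_{q_e}(t^{w'})$.
By Claim~\ref{cla:evaluate} we can test this for all $e$ in parallel.

We run $n$ independent trials, discard every output that is not in $\B_q$, and return the cheapest remaining one.
If none remains, we report that $\B_q$ is empty.
This finishes the proof of Theorem~\ref{thm:equations}.

\section{The Sign as a Quadratic Polynomial: Proof of Theorem~\ref{thm:main}}\label{sec:main}

Say that two edges \emph{cross} if they are of the form $ik$ and $jl$ with $i<j<k<l$.
Over $\F_2$, define
\[
\cro(z):=\sum_{\{e,e'\}\text{ crossing}}z_ez_{e'},
\qquad
q_\sigma(z):=\cro(z)+\sum_{e\in E}\sigma_ez_e .
\]
The next lemma is classical~\cite{Ste90}.
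We include its proof.

\begin{lemma}\label{lem:sign}
The sign of a perfect matching $M$ under the orientation $\sigma$ is $(-1)^{q_\sigma(M)}$.
\end{lemma}

\begin{proof}
It suffices to show that, for a generic skew-symmetric matrix $A$, the product $\prod_{ij\in M,\,i<j}A_{ij}$ has coefficient $(-1)^{\cro(M)}$ in $\Pf A$.
We use induction on $n$ and the expansion
\[
\Pf A=\sum_{j=2}^n(-1)^jA_{1j}\,\Pf A[V\setminus\{1,j\}].
\]
Let $1j\in M$.
Each of the $j-2$ vertices strictly between $1$ and $j$ is either matched to another such vertex, or lies on an edge that crosses $1j$.
So the number of edges of $M$ crossing $1j$ is congruent to $j$ modulo~$2$.
The remaining crossings are those of $M\setminus\{1j\}$, and they are covered by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\B$ be the family of perfect matchings of $G$, viewed as a linear matroid parity instance over $\F_2$.
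By Lemma~\ref{lem:sign},
\begin{equation}\label{eq:criterion}
\sigma\text{ is Pfaffian}
\quad\Longleftrightarrow\quad
q_\sigma+\gamma\in Q_2(\B)\text{ for some }\gamma\in\F_2 .
\end{equation}
Apply Part 1 of Theorem~\ref{thm:equations} with $p=d=2$, and let $Q'$ be the solution space of the resulting system.
Define
\[
\mathcal O:=\{\,\sigma\in\F_2^E\mid q_\sigma+\gamma\in Q'\text{ for some }\gamma\in\F_2\,\}.
\]
The coefficients of $q_\sigma+\gamma$ are affine functions of $(\sigma,\gamma)$.
So the condition $q_\sigma+\gamma\in Q'$ is an inhomogeneous linear system in $m+1$ unknowns.
We solve it by Fact~\ref{fac:nc} and drop the coordinate $\gamma$.
This either shows that $\mathcal O$ is empty, or gives a point of $\mathcal O$ and generators of its direction space.

We always have $Q'\supseteq Q_2(\B)$, and equality holds with probability at least $1-2^{-n}$.
Both assertions now follow from~\eqref{eq:criterion}.
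\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycle}]
We use the standard fact that two perfect matchings have different signs if and only if their symmetric difference contains an odd number of evenly oriented cycles~\cite[Section 8.3]{LP86}.

Let $\ell$ be the length function, and let $M_0(u)$ be the edge of $M_0$ at the vertex $u$.
Give cost $0$ to the edges of $M_0$.
Give cost $2\ell(uv)+\ell(M_0(u))+\ell(M_0(v))$ to every other edge $uv$.
Then a perfect matching $M$ has cost $2\ell(M\triangle M_0)$.

Apply Part 2 of Theorem~\ref{thm:equations} to $q=q_\sigma+q_\sigma(M_0)$.
For every evenly oriented $M_0$-alternating cycle $C$, the matching $M_0\triangle C$ lies in $\B_q$ and has cost $2\ell(C)$.
Conversely, if $M\in\B_q$, then $M\triangle M_0$ contains such a cycle.
Lengths are positive, so for a cheapest $M\in\B_q$ the set $M\triangle M_0$ is a single such cycle, of minimum length.
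\end{proof}

\section{Proof Overview of Theorems~\ref{thm:local} and~\ref{thm:reduction}}

We want to test whether $f_q=0$ from its derivatives at a single point.
The polynomials $f_q$ form a space of dimension $O(m^d)$.
For any space of multilinear polynomials of that dimension, it is known that derivatives of order $O(d\log m)$ at a generic point suffice.
This is the rank concentration phenomenon of~\cite{ASS13}; see also the cone-closed bases of~\cite{FGS18}.
However, genericity is then a condition on a matrix of polynomial size, which appears no easier to check than the original question.

\paragraph{Looking at a few variables.}
We replace this one large condition by many small ones.
Fix a set $S$ of $s$ edges, and regard all other variables as constants.
Forcing $d$ edges outside $S$ into the matching affects the dependence on $S$ through at most $2d$ endpoints of edges in $S$.
So the polynomials $g_U$ span a space of dimension only $s^{O(d)}$ in the variables of $S$, regardless of the size of the graph.
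This is a count of subfunctions in the style of Ne\v{c}iporuk.
For a large constant $s$, the dimension is less than $2^s$.
The differentiation argument behind rank concentration then shows that, at a generic point, $\partial_Sf_q$ is determined by the derivatives $\partial_Jf_q$ with $J\subsetneq S$.

\paragraph{From small sets to large sets.}
Suppose that $J$ is a large minimal set with $\partial_Jf_q(a)\ne0$.
On the coordinates in $J$, the polynomial $f_q$ is then a single monomial centered at $a$.
We choose $S\subseteq J$ and make the coordinates in $J\setminus S$ generic.
At the new point, $\partial_Sf_q$ is nonzero while all lower derivatives in $S$ vanish.
But making coordinates generic cannot destroy goodness, so this is a contradiction.

\paragraph{Finding a good point.}
Goodness asks that certain minors of bounded size be nonzero.
Up to a nonzero factor, each is a formula of bounded size in the variables and the entries of the inverse Tutte matrix.
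Such a formula can be written as a determinant that contains a bounded number of copies of the Tutte matrix.

\paragraph{Organization of the rest of the paper.}
Section~\ref{sec:prelim} collects the facts on Pfaffians that we need.
Section~\ref{sec:local} contains the two proofs.

\section{Pfaffians in Characteristic Two}\label{sec:prelim}

From now on all fields have characteristic $2$, and $G$ has a perfect matching.
An alternating matrix is now a symmetric matrix with zero diagonal.
Its Pfaffian is the sum, over all pairings of the index set, of the product of the paired entries.
It is also the unique square root of the determinant.
The Pfaffian of the empty matrix is $1$, and that of a matrix of odd order is $0$.

Let $T$ be the Tutte matrix of $G$, with $T_{uv}=T_{vu}=x_{uv}$ for $uv\in E$ and zeros elsewhere.
Then $f=\Pf T=\sum_{M\in\B}x^M$ is nonzero.
Put $\Gamma:=T^{-1}$, which is again alternating.

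Each edge has two \emph{ends}, one at each endpoint.
For $J\subseteq E$, let $\ends(J)$ be the set of the $2|J|$ ends of its edges.
Ends of different edges count as different, even if they lie at the same vertex.
For a set $Y$ of ends, let $\Gamma[Y]$ be the alternating matrix indexed by $Y$ whose entry for two ends at the vertices $u$ and $v$ is $\Gamma_{uv}$.

\begin{fact}\label{fac:jacobi}
For every $J\subseteq E$, we have $\partial_Jf=f\cdot\Pf\Gamma[\ends(J)]$.
\end{fact}

\begin{proof}
If two edges of $J$ share a vertex, then $\partial_Jf=0$.
Also $\Gamma[\ends(J)]$ has two equal rows, so its Pfaffian is zero.
Otherwise $J$ is a matching; let $X$ be its vertex set.
Then $\partial_Jf=\Pf T[V\setminus X]$.
Jacobi's identity for complementary minors gives $\det T[V\setminus X]=\det T\cdot\det\Gamma[X]$.
Taking square roots finishes the proof.
\end{proof}

\begin{fact}\label{fac:expand}
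For disjoint sets of ends $Y'$ and $Z$, there is a rational function $c(Y',Z)$ with the following property.
For every set of ends $Y$ disjoint from $Y'$,
\[
\Pf\Gamma[Y\cup Y']=\sum_{Z\subseteq Y,\ |Z|\le|Y'|}c(Y',Z)\,\Pf\Gamma[Y\setminus Z].
\]
\end{fact}

\begin{proof}
Group the pairings of $Y\cup Y'$ by the set $Z$ of elements of $Y$ that are paired into $Y'$.
Let $c(Y',Z)$ be the total weight of those pairings of $Y'\cup Z$ in which every element of $Z$ is paired into $Y'$.
This quantity does not depend on $Y$.
\end{proof}

\begin{remark}[An explicit criterion]
Combine \eqref{eq:fq}, \eqref{eq:criterion}, and Fact~\ref{fac:jacobi}, and put $x_{ij}=0$ for non-edges.
Then $\sigma$ is Pfaffian if and only if the rational function
\[
\sum_{i<j<k<l}x_{ik}x_{jl}\,\big(\Gamma_{ij}\Gamma_{kl}+\Gamma_{ik}\Gamma_{jl}+\Gamma_{il}\Gamma_{jk}\big)
\;+\;\sum_{ij\in E}\sigma_{ij}\,x_{ij}\,\Gamma_{ij}
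\]
is the constant $0$ or the constant $1$.
Evaluating it at a random point of $K^E$ takes $O(n^3+m^2)$ operations in a finite field $K$.
If $\sigma$ is not Pfaffian, then $f$, $f_{q_\sigma}$, and $f_{q_\sigma+1}$ are nonzero polynomials of degree $n/2$.
By the Schwartz--Zippel lemma, the value is then defined and lies outside $\{0,1\}$ with probability at least $1-3n/(2|K|)$.
\end{remark}

\section{A Local Test for Equations: Proof of Theorems~\ref{thm:local} and~\ref{thm:reduction}}\label{sec:local}

\subsection{The rank at a generic point}

Fix $S\subseteq E$ with $|S|=s$.
By Fact~\ref{fac:jacobi}, the entries of $N_S(x)$ are
\begin{equation}\label{eq:entry}
\partial_Jg_U=\sum_{M\supseteq U\cup J}x^{M\setminus J}
=x^{U\setminus J}\,\partial_{U\cup J}f
=f\cdot x^{U\setminus J}\cdot\Pf\Gamma[\ends(U\cup J)].
\end{equation}

\begin{lemma}\label{lem:rank}
The rank of $N_S(x)$ over $K(x)$ is less than $2^s$.
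\end{lemma}

\begin{proof}
For $I\subseteq S$ with $|I|\le d$ and $Z\subseteq\ends(S)$ with $|Z|\le2d$, define a row vector $h_{I,Z}$, indexed by the sets $J\subseteq S$, as follows:
\[
h_{I,Z}(J):=
\begin{cases}
x^{I\setminus J}\,\Pf\Gamma[\ends(I\cup J)\setminus Z], & \text{if } Z\subseteq\ends(I\cup J),\\
0, & \text{otherwise.}
\end{cases}
\]
There are at most $(s+1)^d(2s+1)^{2d}$ such vectors.

Consider the row $U$ of $N_S(x)$, and put $I=U\cap S$ and $U'=U\setminus S$.
Apply Fact~\ref{fac:expand} to~\eqref{eq:entry} with $Y=\ends(I\cup J)$ and $Y'=\ends(U')$.
For every $J\subseteq S$ we get
\[
\partial_Jg_U=f\cdot x^{U'}\sum_{Z\subseteq\ends(S),\ |Z|\le2|U'|}c(\ends(U'),Z)\;h_{I,Z}(J).
\]
The coefficients do not depend on $J$.
So every row of $N_S(x)$ lies in the span of the vectors $h_{I,Z}$, and the lemma follows from~\eqref{eq:s}.
\end{proof}

\begin{lemma}\label{lem:top}
Over $K(x)$, we have $\rank N_S(x)=\rank N'_S(x)$.
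\end{lemma}

\begin{proof}
Let $C_J$ be the column of $N_S(x)$ indexed by $J$.
Since every $g_U$ is multilinear, for $e\in S$ we have
\[
\partial_eC_J=\begin{cases}C_{J\cup\{e\}},&\text{if } e\notin J,\\ 0,&\text{if } e\in J.\end{cases}
\]
Give the elements of $S$ the weights $1,2,4,\dots,2^{s-1}$, and write $J\prec J'$ if $J$ is lighter than $J'$.
This is a total order on the subsets of $S$.
Call $J_0$ \emph{dependent} if
\begin{equation}\label{eq:dependent}
C_{J_0}=\sum_{J\prec J_0}\alpha_JC_J\qquad\text{for some }\alpha_J\in K(x).
\end{equation}
There are $2^s$ columns, so some set is dependent by Lemma~\ref{lem:rank}.

Let $J_0$ be dependent and $e\in S\setminus J_0$.
Differentiating~\eqref{eq:dependent} gives
\[
C_{J_0\cup\{e\}}=\sum_{J\prec J_0}(\partial_e\alpha_J)\,C_J+\sum_{J\prec J_0,\ e\notin J}\alpha_J\,C_{J\cup\{e\}} .
\]
Every set that indexes a column on the right is lighter than $J_0\cup\{e\}$.
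Hence $J_0\cup\{e\}$ is dependent.
Repeating this step shows that $S$ is dependent, which proves the lemma.
\end{proof}

\subsection{The order of vanishing at a good point}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $q\in Q_d(\B)$, then $f_q=0$ and all its derivatives vanish.
Suppose now that $f_q\ne0$.
Since $f_q$ is multilinear,
\[
f_q(a+y)=\sum_{J\subseteq E}\partial_Jf_q(a)\,y^J .
\]
So there is an inclusionwise minimal set $J$ with $\lambda:=\partial_Jf_q(a)\ne0$.
We have to show that $|J|<s$.

Assume that $|J|\ge s$, and choose $S\subseteq J$ with $|S|=s$.
By the minimality of $J$,
\begin{equation}\label{eq:monomial}
f_q(a+y)=\lambda\,y^J\qquad\text{when }y_e=0\text{ for all }e\notin J .
\end{equation}
Take indeterminates $y_e$ for $e\in J\setminus S$, and define a point $b$ over the field they generate over $K$:
\[
b_e:=\begin{cases}a_e+y_e,&\text{if } e\in J\setminus S,\\ a_e,&\text{otherwise.}\end{cases}
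\]
By~\eqref{eq:monomial},
\[
\partial_{J'}f_q(b)=0\quad\text{for all }J'\subsetneq S,
\qquad\text{and}\qquad
\partial_Sf_q(b)=\lambda\,y^{J\setminus S}\ne0 .
\]
Recall that $f_q=\sum_Uq_Ug_U$.
So the row vector $(q_U)_U$ annihilates $N'_S(b)$ but not $N_S(b)$.
Therefore
\begin{equation}\label{eq:gap}
\rank N'_S(b)<\rank N_S(b).
\end{equation}
On the other hand, $a$ is a specialization of $b$, and $b$ is a specialization of $x$.
The rank of a matrix of polynomials cannot increase under specialization.
Using the goodness of $a$ and Lemma~\ref{lem:top}, we get
\[
\rank N'_S(b)\ \ge\ \rank N'_S(a)\ =\ \rank N'_S(x)\ =\ \rank N_S(x)\ \ge\ \rank N_S(b).
\]
This contradicts~\eqref{eq:gap}.
\end{proof}

\subsection{Constructing a good point}

Let $\mathcal M$ be the list of all minors of all the matrices $N'_S(x)$, each given by its row and column sets.
Every minor has order less than $2^s$.
So $|\mathcal M|\le m^{O(1)}$ for fixed $d$, and every minor has degree less than $2^s$ in each variable.

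\begin{lemma}\label{lem:readk}
There is a $k=k(d)$ with the following property.
Suppose that some of the variables are replaced by elements of a finite field $K$, in such a way that $f$ remains nonzero.
Then, for every $\mu\in\mathcal M$, one can construct in polynomial time a read-$k$ determinant that is zero if and only if $\mu$ becomes zero under this substitution.
\end{lemma}

\begin{proof}
After the substitution, $T$ is still invertible over the field of rational functions in the remaining variables, and~\eqref{eq:entry} still holds.
Let $\mu$ have order $r$.
Expand $\mu$, and expand each Pfaffian in~\eqref{eq:entry}, which has order at most $2(s+d)$.
This writes $\mu/f^r$ as a sum of products whose factors are constants, variables, or entries of $\Gamma$.
The total number of factors is at most some $L=L(d)$.

Say that a triple $(u,A,v)$ \emph{represents} the function $u^TA^{-1}v$.
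Here $u$ and $v$ are constant vectors, and $A$ is an invertible matrix whose entries are constants or variables.
An entry of $\Gamma$ is represented with $A=T$ and unit vectors.
A constant or variable $\xi$ is represented with $A=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$ and unit vectors.
If two functions are represented by $(u_1,A_1,v_1)$ and $(u_2,A_2,v_2)$, then their sum and their product are represented by
\[
\left(\begin{pmatrix}u_1\\u_2\end{pmatrix},\begin{pmatrix}A_1&0\\0&A_2\end{pmatrix},\begin{pmatrix}v_1\\v_2\end{pmatrix}\right)
\quad\text{and}\quad
\left(\begin{pmatrix}u_1\\0\end{pmatrix},\begin{pmatrix}A_1&v_1u_2^T\\0&A_2\end{pmatrix},\begin{pmatrix}0\\v_2\end{pmatrix}\right).
\]
These are the usual linearization rules; no signs appear because the characteristic is $2$.

We obtain a representation $(u,A,v)$ of $\mu/f^r$ in which each variable occurs at most $k:=2L$ times.
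Finally,
\[
\det\begin{pmatrix}A&v\\u^T&0\end{pmatrix}=\det A\cdot u^TA^{-1}v ,
\]
and $\det A\ne0$.
So this read-$k$ determinant is zero if and only if $\mu$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The polynomial $\det T=f^2$ is a read-$2$ determinant.
So the oracle can test whether $f$ is zero, also after a partial substitution.
If $f=0$, then every polynomial is an equation and every orientation is Pfaffian.

Otherwise, use Lemma~\ref{lem:readk} to find the nonzero members of $\mathcal M$.
Let $\mathcal M^*$ consist of these and $f$.
Construct the smallest field $K$ of characteristic $2$ with more than $2^s|\mathcal M^*|$ elements.
It has polynomial size.

We assign values from $K$ to the variables one at a time, keeping every member of $\mathcal M^*$ nonzero.
A nonzero polynomial of degree less than $2^s$ in $x_e$ becomes zero for fewer than $2^s$ values of $x_e$.
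Hence a suitable value exists at every step.
We find one by trying all elements of $K$.
For each of them we first test $f$, and then test the other members by Lemma~\ref{lem:readk}.

At the final point $a$, every nonzero minor of every $N'_S(x)$ is still nonzero.
So $a$ is good.
By Theorem~\ref{thm:local}, the space $Q_d(\B)$ is the set of solutions over $\F_2$ of
\[
\sum_{|U|\le d}q_U\,\partial_Jg_U(a)=0\qquad(J\subseteq E,\ |J|<s).
\]
The coefficients are computed from $T(a)^{-1}$ by~\eqref{eq:entry}, which holds for all $U,J\subseteq E$.
Writing them in an $\F_2$-basis of $K$ gives a linear system of polynomial size over $\F_2$.
For $d=2$, the Pfaffian orientations are then obtained from~\eqref{eq:criterion}, as in Section~\ref{sec:main}.
\end{proof}

\end{document}
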